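\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\begin{document}

\title{Robust Hamiltonian chaos without elliptic orbits,\\ tangencies or domination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 3$ and large $r$ we construct a $C^r$-open set of Hamiltonians with $n$ degrees of freedom whose flow on a compact energy level has no dominated splitting, although all its periodic orbits are hyperbolic and it has no homoclinic tangencies. The periodic orbits are dense, and the Liouville measure is Bernoulli with non-zero Lyapunov exponents. Thus a completely chaotic Hamiltonian system may be neither partially hyperbolic nor volume-hyperbolic, and still no smooth Hamiltonian perturbation creates an elliptic orbit or universal dynamics. In particular, Newhouse's dichotomy and the implication ``stable ergodicity $\Rightarrow$ domination'' fail for chaotic Hamiltonian flows in high smoothness.
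\end{abstract}

\section{Universal dynamics and robust chaos}\label{intro}

A central problem of chaotic dynamics is to find out which properties of a non-hyperbolic system can survive all small perturbations. Besides uniform hyperbolicity, the standard robust structures are partial hyperbolicity and volume-hyperbolicity. Turaev \cite{T} suggested that there might be no others. He proposed, as a guiding principle for systems with non-trivial dynamics, that in the absence of these two structures bifurcations should produce all the dynamics that the dimension allows. He supported it by proving that a $C^r$-generic surface map from the absolute Newhouse domain is universal, i.e. its renormalized iterations approximate all orientation-preserving diffeomorphisms of a disc into the plane. The area-preserving counterpart was proved in \cite{GTS}.

For a conservative system, both structures require a dominated splitting. We recall the definition for a non-singular vector field $Z$ on a closed manifold $N$. The linearized flow acts on $TN$ and on the normal bundle $TN/\R Z$. A continuous invariant decomposition $E\oplus F$ of one of these bundles, with $E,F\neq 0$, is {\em dominated} if, for some time $t>0$, every unit vector of $F$ becomes at least twice as long as every unit vector of $E$ at the same point. We say that the flow has {\em no dominated splitting} if neither bundle has such a decomposition.

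When perturbations need only be $C^1$-small, there is a large body of theorems behind the principle. Lack of domination leads to homoclinic tangencies \cite{Wen}, to sinks or sources \cite{BDP}, to universal dynamics \cite{BD}, and to zero Lyapunov exponents \cite{BV}. For Hamiltonian flows, where this means $C^2$-small perturbations of the Hamiltonian, a compact regular energy level is either Anosov or acquires a quasi-elliptic periodic orbit after a perturbation. This is Newhouse's dichotomy \cite{Ne}; see also \cite{BRT1}. In the same topology, a stably ergodic level must be partially hyperbolic \cite{BRT2}; see \cite{HT} for symplectic maps.

We show that in high smoothness there is a further kind of robust chaos.

\begin{theorem}\label{main}
For every $n\geq3$ there exist a closed connected manifold $N$ of dimension $2n-1$, a $C^\infty$ symplectic form on $M=N\times[-e_0,e_0]$ (for some $e_0>0$), an integer $r$ and $\varepsilon>0$ with the following property. Let $e$ be the coordinate on $[-e_0,e_0]$. For every Hamiltonian $H$ such that $\|H-e\|_{C^r}<\varepsilon$, the flow on the level $\{H=0\}$ satisfies:

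\noindent{\rm(a)} it has no dominated splitting;

\noindent{\rm(b)} every periodic orbit is hyperbolic, with no multipliers in the annulus $\frac14<|\mu|<4$, and all intersections of stable and unstable manifolds of periodic orbits are transverse;

\noindent{\rm(c)} periodic orbits are dense, and any two of them are homoclinically related;

\noindent{\rm(d)} it is Bernoulli with respect to the Liouville measure, and all Lyapunov exponents transverse to the flow are non-zero.
\end{theorem}

Multipliers and exponents are always taken within the energy level. Adding a constant to $H$, we get the same conclusions for an interval of energies.

By (b), a renormalized iteration of a Poincar\'e map of such a flow cannot be $C^1$-close to a given map with a non-degenerate elliptic fixed point. Hence\\
{\em there is an open set of chaotic Hamiltonian systems which are neither partially hyperbolic nor volume-hyperbolic, and which contains no universal systems, no homoclinic tangencies and no elliptic orbits.}

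To our knowledge, these are also the first smooth invertible systems that are stably Bernoulli and have no dominated splitting. The stably ergodic examples of \cite{Ta} are not partially hyperbolic, but they are dominated. Robust non-uniform hyperbolicity without domination was found in \cite{ACS} for non-invertible maps.

The closest earlier result is due to Herman \cite{He}. Zehnder \cite{Ze} had noticed that, for a suitable constant symplectic form on a torus, an energy level can be a torus with a linear Diophantine flow. Herman proved that this persists under all smooth perturbations of the Hamiltonian, because the frequency ratios are fixed by the cohomology class of the form. Those levels are robustly ergodic and have neither domination nor elliptic orbits. However, their dynamics is trivial: they have no periodic orbits at all, and all their exponents vanish. We use Herman's mechanism to protect two thin invariant sets inside a chaotic level.

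Namely, our flow has two normally hyperbolic tori $\Lambda_\pm$ of Zehnder's type, of codimension $2$ in $N$. Every other orbit meets a cross-section $T$, and the return map to $T$ is uniformly hyperbolic. An orbit can stay near $\Lambda_\pm$ for an arbitrarily long time. During this time all but one of its unstable directions, and all but one of its stable directions, are neutral, and this rules out domination between them. Ordinarily, a perturbation would use this long time to turn an unstable direction into a stable one, and so create a tangency. Here it cannot, since the motion on the perturbed tori is still linear. The following theorem isolates this mechanism; it applies to non-conservative perturbations too.

\begin{theorem}\label{gen}
There is a $C^\infty$ vector field $X$ on $N$ with two invariant tori $\Lambda_\pm\cong\T^{2n-3}$ such that the following holds. Let $Z$ be a $C^2$ vector field, sufficiently $C^2$-close to $X$, which is tangent to $\Lambda_\pm$ and equals there constant vectors $V_\pm$, each with rationally independent components. Then $Z$ satisfies {\rm(a)} and {\rm(b)}, and every ergodic measure, except for the Haar measures on $\Lambda_\pm$, is hyperbolic. If $Z$ preserves a volume with a positive $C^1$ density, then this volume is ergodic and {\rm(c)} holds. If, in addition, $V_-$ is a negative multiple of $V_+$, then the flow is Bernoulli.
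\end{theorem}

The global geometry is modelled on the Anosov flow of Bonatti and Langevin \cite{BL}, which has a transverse torus met by all orbits but one. Torus bundles over a finite cover of that flow were used in \cite{Zh} to build Anosov flows; in our construction the tori over the exceptional orbits are kept neutral instead. The proof of ergodicity is a Hopf argument. It uses an idea of Katok and Burns \cite{KB}: invariant cones force Pesin manifolds to be large.

The scope of Theorem \ref{main} should be stated clearly. It concerns Hamiltonian perturbations, and it is essential that the symplectic form is not exact. We do not decide whether the same phenomenon can be robust in the class of all vector fields, or for exact forms, or for diffeomorphisms. We do not estimate $r$; by the results quoted above, it cannot be $2$.

We construct $X$ in Section \ref{constr} and deduce Theorem \ref{main} from Theorem \ref{gen} in Section \ref{lock}. The remaining two sections prove Theorem \ref{gen}.

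\section{Construction of the flow}\label{constr}

Put $k=n-1\geq2$ and $m=2k-1$. We write the points of $\T^{2k}=\R^{2k}/\mathbb{Z}^{2k}$ as $(x,z)$, where $x\in\T^1$ is the first coordinate and $z\in\T^m$.

\subsection{Linear data}

Let $B$ be the direct sum of $k$ copies of the matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Then $\R^{2k}=E^u\oplus E^s$, where both summands have dimension $k$, and $B$ acts on them as multiplication by $\lambda_0>1$ and by $\lambda_0^{-1}$. We write $v=v^u+v^s$ and use the norm $|v|=\max(|v^u|,|v^s|)$, with Euclidean norms on the summands.

The functional $v\mapsto dx(v^u)$ is not identically zero on the hyperplane $\{x=0\}=\R^m$. So we can choose a Diophantine vector $V\in\R^m$ such that
$$\kappa:=dx(V^u)>0.$$
Note that $dx(V^s)=-\kappa$. Hence $E^u=\R V^u\oplus K^u$ and $E^s=\R V^s\oplus K^s$, where $K^{u,s}=E^{u,s}\cap\ker dx$. Define a constant symplectic form $\Omega$ as follows: $\Omega(V^u,V^s)=\kappa$, the spaces $K^u$ and $K^s$ are paired in any non-degenerate way, and all other pairings within and between the four summands vanish. Then $E^u$ and $E^s$ are Lagrangian, so $B$ preserves $\Omega$. Evaluating on each summand, we find $i_V\Omega=-dx$. Therefore
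\begin{equation}\label{Om}
\Omega=dx\wedge\zeta+\Omega_0,\qquad \zeta(V)=1,\qquad i_V\Omega_0=0,
\end{equation}
where $\zeta$ and $\Omega_0$ are constant forms in the variables $z$. As $\Omega$ is non-degenerate, $\mu_0:=\zeta\wedge\Omega_0^{k-1}$ is a volume form on $\T^m$, and $i_V\mu_0=\Omega_0^{k-1}$.

\subsection{A block with two invariant tori}

Take two copies (``sheets'') of the cylinder $\{x\in\T^1,\ |y|\leq1\}$. Cut them along the segment $\{\frac14\leq x\leq\frac34,\ y=0\}$ and glue them crosswise. We obtain a connected surface $\Sigma$, a double cover of the cylinder with branch points $O_\pm$ over $(\pm\frac14,0)$. Near $O_\pm$ we use the smooth coordinates $w=(a,b)$ given by $(a+ib)^2=y+2i(x\mp\frac14)$, i.e.
\begin{equation}\label{ab}
x=\pm\tfrac14+ab,\qquad y=a^2-b^2.
\end{equation}
Choose an area form $\sigma$ on $\Sigma$ equal to $dy\wedge dx$ near the boundary and to $da\wedge db$ near $O_\pm$; these orientations agree. Define $Y$ by $i_Y\sigma=dx$. The field $Y$ preserves $x$, and it strictly increases $y$ outside $O_\pm$. Near $O_\pm$ it has the form $\dot a=a$, $\dot b=-b$. Its orbits with $|x|<\frac14$ cross $\Sigma$ within one sheet, and its orbits with $\frac14<x<\frac34$ change sheets.

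Let $c$ be a $C^\infty$ function on $\Sigma$ which vanishes near the boundary and equals $\pm1$ near $O_\pm$. On the block $W=\Sigma\times\T^m$ put
\begin{equation}\label{X}
X=Y+cV,\qquad \omega=c\,\sigma+dx\wedge\zeta+\Omega_0 .
\end{equation}
The form $\omega$ is closed, and (\ref{Om}) gives
$$i_X\omega=c\,dx-c\,dx=0,\qquad
\omega^k=k\,(c\,\sigma+dx\wedge\zeta)\wedge\Omega_0^{k-1}=k\,i_X(\sigma\wedge\mu_0).$$
Since $X$ has no zeros, $\omega$ has rank $2k$ everywhere and $X$ spans its kernel. The tori $\Lambda_\pm=\{O_\pm\}\times\T^m$ are invariant, with $\dot z=\pm V$ on them.

The entrance $\{y=-1\}$ and the exit $\{y=1\}$ of $W$ each consist of two copies of $\T^{2k}$, numbered by the sheets. Near them $X=\partial_y$ and $\omega=\Omega$. An orbit which enters on the sheet $i$ at a point $(x,z)$ with $x\neq\pm\frac14$ exits at the point
\begin{equation}\label{P0}
P_0(x,z)=(x,\;z+s_i(x)V),
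\end{equation}
where $s_i(x)$ is the time integral of $c$ along the orbit. On either side of $x=\pm\frac14$ we have $s_i(x)=\mp\ln|x\mp\frac14|$, up to a term which is smooth up to $x=\pm\frac14$. So $s_i$ runs from $-\infty$ to $+\infty$ on $(-\frac14,\frac14)$, and from $+\infty$ to $-\infty$ on $(\frac14,\frac34)$, with $|s_i'|\to\infty$ at the endpoints. By changing $c$ in flow boxes away from $O_\pm$ and from the boundary, we can add to $s_i$ any smooth function with compact support in these intervals. We may therefore fix $c$ so that
\begin{equation}\label{shear}
|s_i'(x)|\geq 2/\kappa\ \mbox{ everywhere},\qquad s_1(0)=0,\qquad s_1'(0)>0.
\end{equation}

\subsection{The gluing map}

We will glue the exit to the entrance by a strongly hyperbolic map. We include in it a factor $G$ whose only purpose is to produce complex multipliers.

\begin{lemma}\label{G}
For every linear map $R:E^u\to E^u$ with $\det R>0$ there is an $\Omega$-preserving $C^\infty$ diffeomorphism $G$ of $\T^{2k}$ such that $G(0)=0$, the derivative $DG(0)$ preserves $E^u$ and $E^s$ and equals $R$ on $E^u$, and $DG(p)E^u\cap E^s=\{0\}$ for all $p$.
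\end{lemma}

{\em Proof}. Take linear coordinates $u$ on $E^u$ and $\eta$ on $E^s$ with $\Omega=du\wedge d\eta$. Let $\psi_t$, $0\le t\le1$, be a compactly supported isotopy of $\R^k$ such that $\psi_0=id$ and $\psi_1=R^{-1}$ near zero. Given $\epsilon>0$, there is a smooth compactly supported function $\chi:\R^k\to[0,1]$, equal to $1$ near zero, with $|\eta|\,|\nabla\chi(\eta)|\leq\epsilon$ (take a slowly varying function of $\ln|\eta|$). Put
$$S(\bar u,\eta)=\langle\eta,\psi_{\chi(\eta)}(\bar u)\rangle .$$
Then $\partial^2S/\partial\eta\,\partial\bar u=D\psi_{\chi(\eta)}(\bar u)+O(\epsilon)$ is invertible for small $\epsilon$. So the maps $(\bar u,\eta)\mapsto(S_\eta,\eta)$ and $(\bar u,\eta)\mapsto(\bar u,S_{\bar u})$ are local diffeomorphisms of $\R^{2k}$. They equal the identity outside a compact set, hence they are diffeomorphisms.

Thus $S$ generates a compactly supported symplectic map $G:(S_\eta,\eta)\mapsto(\bar u,S_{\bar u})$. Near zero it is $(u,\eta)\mapsto(Ru,(R^{\top})^{-1}\eta)$. If $v\in E^u$ and $DG\,v\in E^s$, then both $d\eta$ and $d\bar u$ vanish on the vector $(v,DG\,v)$ tangent to the graph of $G$. As $(\bar u,\eta)$ are coordinates on the graph, $v=0$. Conjugation by a homothety makes the support small, and then $G$ descends to the torus. ~$\Box$

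\medskip
The $E^u\to E^u$ block of $DP_0(0)$ on the first sheet is $Q:v\mapsto v+s_1'(0)\,dx(v)V^u$. Its determinant $1+\kappa s_1'(0)$ is positive. Choose $R$ such that $RQ$ has the eigenvalues $\pm2\sqrt{-1}$ and $k-2$ eigenvalues equal to $1$. Then $\det R>0$, and we take $G$ from Lemma \ref{G}.

Consider the closed cone of pairs of vectors
$${\cal K}=\{(v,\;v+tV):\ v\in\R^{2k},\ \ |t|\geq(2/\kappa)\,|dx(v)|\}.$$
By (\ref{P0}) and (\ref{shear}), it contains all pairs $(v,DP_0v)$. Suppose $(v,v')\in{\cal K}$ has $v^s=0$ and $v'^{u}=0$. Then $v=-tV^u$, so $|t|\geq2|t|$, and $v=v'=0$. The same implication holds for the pairs $(v,DG(p)v)$, by Lemma \ref{G}. By compactness, there is a constant $L$ such that
\begin{equation}\label{L}
|v|+|v'|\leq L\,(|v^s|+|v'^{u}|)
\end{equation}
for all pairs of these two kinds, with strict inequality for the non-zero ones.

Let $A$ be a high power of $B$, with eigenvalues $\lambda^{\pm1}$, such that $\lambda^2\geq10L$. Glue each exit torus of $W$ to the entrance torus with the same number by the map $A^2GA^2$. This map preserves $\Omega$. We obtain a closed connected manifold $N$ of dimension $2k+1=2n-1$, with a smooth closed form $\omega$ of rank $2k$ and a smooth field $X$ spanning its kernel.

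The glued tori form a cross-section $T=T_1\cup T_2$. On each $T_i$ we use the coordinate $q\in\T^{2k}$ for which the entrance coordinate is $(x,z)=Aq$. If a field close to $X$ has the entrance-to-exit map $P$, then its return map to $T$ is
\begin{equation}\label{Psi}
\Psi=(AGA)\circ(APA).
\end{equation}

For $X$ itself, $0\in T_1$ is a fixed point of $\Psi$. Since $DG(0)$ commutes with $A$, the matrix $\lambda^{-4}D\Psi(0)$ is conjugate to $\lambda^{-4}A^4DG(0)DP_0(0)$. As $\lambda\to\infty$, its spectrum tends to that of $RQ$ together with $k$ zeros. We take $\lambda$ so large that\\
{\em the two largest multipliers of this fixed point form a non-real conjugate pair, strictly larger in modulus than all the others.}\\
Since $\Psi$ is symplectic, the analogous statement holds for the two smallest multipliers. We denote this periodic orbit by $\Gamma$. The construction is complete.

\section{Persistence of the linear tori}\label{lock}

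Take a $1$-form $\vartheta$ on $N$ with $\vartheta(X)=1$. For small $e_0$, the form $\varpi=\omega+d(e\vartheta)$ is symplectic on $M=N\times[-e_0,e_0]$. On $\{e=0\}$ we have $i_X\varpi=-de$, so $X$ is the Hamiltonian field of $e$ on its zero level.

If $H$ is $C^r$-close to $e$, then $\{H=0\}$ is the graph of a $C^r$-small function $h$ on $N$. Identify this graph with $N$. The restriction of $\varpi$ becomes $\omega_H=\omega+d(h\vartheta)$, which is cohomologous to $\omega$. The Hamiltonian field becomes a field $X_H$ which spans $\ker\omega_H$ and is $C^{r-1}$-close to $X$. Theorem \ref{main} follows at once from Theorem \ref{gen} and the next lemma, which is Herman's argument \cite{He} applied to the tori $\Lambda_\pm$.

\begin{lemma}\label{kam}
If $r$ is large enough, then for every $H$ sufficiently $C^r$-close to $e$ there is a $C^3$ diffeomorphism $\Theta$ of $N$ such that the field $Z=\Theta^*X_H$ equals $\nu_\pm V$ on $\Lambda_\pm$, for some constants $\nu_-<0<\nu_+$. Moreover, $Z\to X$ in $C^2$ as $H\to e$ in $C^r$.
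\end{lemma}

{\em Proof}. We use the Arnold--Moser normal form in finite smoothness \cite{Mo,Ze2}:\\
{\em for a Diophantine $V$ and every $j$ there is $j'$ such that every vector field $F$ on $\T^m$, sufficiently $C^{j'}$-close to $V$, can be written as $F=\phi_*V+\beta$, where $\beta\in\R^m$, and the diffeomorphism $\phi$ tends to the identity in $C^j$ as $F\to V$ in $C^{j'}$.}\\
Each of the finitely many steps below loses finitely many derivatives. So ``close'' will mean close in a $C^j$-norm, where $j$ can be made as large as needed by the choice of $r$.

The torus $\Lambda_\pm$ has normal exponents $1$ and $-1$, and the flow on it is isometric. It is therefore normally hyperbolic of every order. By \cite{HPS}, $X_H$ has an invariant torus $\{w=w_H(z)\}$ with $w_H$ close to zero. In the coordinate $z$, the restriction of $\omega_H$ to this torus is a closed form $\Omega_H$, close and cohomologous to $\Omega_0$. Define a field $F$ on $\T^m$ by
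$$i_F\mu_0=\Omega_H^{k-1}.$$
It is close to $V$, spans the kernel of $\Omega_H$, and preserves $\mu_0$. For every constant $1$-form $\alpha$, the integral $\int\alpha(F)\mu_0=\int\alpha\wedge\Omega_H^{k-1}$ depends only on the cohomology class of $\Omega_H$. So the mean value of $F$ is exactly $V$.

Write $F=\phi_*V+\beta$ and $\phi^{-1}=id+\psi$, with $\psi$ periodic. Then
$$F+D\psi\cdot F=V+\beta+D\psi\cdot\beta .$$
Both terms containing $D\psi$ have zero mean, because $F$ and $\beta$ are divergence-free. Taking the means, we obtain $\beta=0$.

The field $X_H$ is tangent to the torus, so it also lies in the kernel of $\Omega_H$. Hence, after the coordinate change $\phi^{-1}$, it takes the form $\dot z=g(z)V$ with $g$ close to $\pm1$. Let $1/\nu_\pm$ be the mean of $1/g$. Since $V$ is Diophantine, the equation $\partial_Vu=\nu_\pm/g-1$ has a solution $u$ close to zero. In the coordinate $z+u(z)V$ the field equals $\nu_\pm V$.

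We have found an embedding $z\mapsto(w_*(z),z+z_*(z))$, with $w_*$ and $z_*$ small in $C^3$, which takes $\nu_\pm V$ to $X_H$. Put $\Theta(w,z)=(w,z)+\chi(w)(w_*(z),z_*(z))$ near each torus, where $\chi$ is a fixed cut-off function equal to $1$ near $w=0$, and put $\Theta=id$ elsewhere. ~$\Box$

\section{Passage near the tori}\label{pass}

From now on $Z$ is a field as in Theorem \ref{gen}. Let $P$ be its entrance-to-exit map in $W$, and let $\tau$ be the passage time. Both are defined on an open set. The letter $C$ denotes constants which do not depend on $Z$ or on the orbit. Fix a small $\delta>0$ and put
$$U_\pm=\{|a|\leq\delta,\ |b|\leq\delta\}\times\T^m,\qquad U=U_+\cup U_-,$$
where $(a,b)$ are the coordinates (\ref{ab}) near $O_\pm$. The next lemma is the key estimate: inequality (\ref{L}) survives the perturbation, however long the passage is.

\begin{lemma}\label{passage}
If $Z$ is sufficiently $C^2$-close to $X$, then:

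\noindent{\rm(i)} every forward or backward semi-orbit that does not meet $T$ tends to $\Lambda_+$ or $\Lambda_-$;

\noindent{\rm(ii)} an orbit crossing $W$ meets $U$ in at most one segment and spends a time at most $C$ outside $U$; if it meets $U_\pm$, then the total increment $\Delta\in\R^{2k}$ of $(x,z)$ along it satisfies
\begin{equation}\label{drift}
|\Delta-\tau V_\pm|\leq C;
\end{equation}

\noindent{\rm(iii)} every pair $v$, $v'=DP\,v$ satisfies {\rm(\ref{L})} and
\begin{equation}\label{dtau}
|d\tau(v)|\leq C\,(|v|+|v'|).
\end{equation}
\end{lemma}

{\em Proof}. Outside $U$, the derivative of $y$ along $Z$ is positive and bounded away from zero. Orbits enter $U$ through the faces $|b|=\delta$, where $y\leq0$, and leave it through the faces $|a|=\delta$, where $y\geq0$. So an orbit segment in $W$ visits $U$ at most once and spends a bounded time outside $U$.

In $U_\pm$ the system is
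$$\dot a=a+f_1,\qquad \dot b=-b+f_2,\qquad \dot z=V_\pm+f_3,$$
where $\epsilon:=\|f\|_{C^2}$ is small. By the assumption on $Z$, $f$ vanishes identically at $w=0$. With $|w|=|a|+|b|$, this gives
\begin{equation}\label{f}
|f|+|\partial_zf|\leq C\epsilon|w|,\qquad |\partial_wf|\leq C\epsilon .
\end{equation}

We need an elementary fact. Suppose $\dot a=a+g_1(t)$ and $\dot b=-b+g_2(t)$ on an interval $[0,t_*]$. Solving the first equation backward from $t_*$ and the second forward from $0$, we get
\begin{align}
\int_0^{t_*}(|a|+|b|)\,dt&\leq |a(t_*)|+|b(0)|+\int_0^{t_*}(|g_1|+|g_2|)\,dt,\label{e1}\\
|a(0)|+|b(t_*)|&\leq e^{-t_*}\big(|a(t_*)|+|b(0)|\big)+\int_0^{t_*}(|g_1|+|g_2|)\,dt.\label{e2}
\end{align}
For an orbit segment in $U_\pm$ these inequalities and (\ref{f}) give, for small $\epsilon$,
\begin{equation}\label{int}
\int_0^{t_*}|w|\,dt\leq4\delta,\qquad |a(0)|+|b(t_*)|\leq C(e^{-t_*}+\epsilon).
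\end{equation}
If a semi-orbit stays in $U_\pm$, then $w$ is integrable along it and has a bounded derivative, so $w\to0$. This proves (i). Also $\int|f_3|\,dt\leq C\epsilon$, which proves (\ref{drift}) and thus (ii).

Now let $\xi=(\xi_a,\xi_b,\xi_z)$ be a solution of the variational equation along the same segment. By (\ref{f}),
$$\dot\xi_a=\xi_a+g_1,\quad \dot\xi_b=-\xi_b+g_2,\quad \dot\xi_z=g_3,\qquad
|g|\leq C\epsilon\,(|\xi_a|+|\xi_b|+|w|\,|\xi_z|).$$
Here the norm of a triple is the sum of the norms of its components. Put $J=\int_0^{t_*}|g|\,dt$ and $I=|\xi(0)|+|\xi(t_*)|$. By (\ref{e1}), $\int(|\xi_a|+|\xi_b|)\,dt\leq I+J$, and clearly $\sup|\xi_z|\leq I+J$. Using (\ref{int}), we get $J\leq C\epsilon(I+J)$, hence $J\leq C\epsilon I$. Now (\ref{e2}) gives
\begin{equation}\label{var}
|\xi_a(0)|+|\xi_b(t_*)|+|\xi_z(t_*)-\xi_z(0)|\leq(e^{-t_*}+C\epsilon)\,I .
\end{equation}

Recall that (\ref{L}) is strict on ${\cal K}\setminus\{0\}$. So (iii) follows, by contradiction, from this claim:\\
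{\em for any sequence of fields $Z_l\to X$ as in Theorem \ref{gen}, any orbits of $Z_l$ crossing $W$, and any pairs $v_l$, $v_l'=DP\,v_l$ over these orbits with $|v_l|+|v_l'|=1$, there is a subsequence along which $t_l:=-d\tau(v_l)$ is bounded and $(v_l,v_l')$ converges to a pair in ${\cal K}$.}

To prove the claim, assume that $(v_l,v'_l)\to(v,v')$; we pass to subsequences freely. If the passage times are bounded, then the orbits converge to an orbit of $X$ crossing $W$. In this case $t_l$ converges and $v'=DP_0v$, as required.

Otherwise, the orbits spend a time tending to infinity in $U_+$ or in $U_-$, and a bounded time before and after. The linearized flow takes $v_l$ at the entrance of $W$ to $v_l'+t_lZ_l$ at the exit. Divide these vectors by $\max(1,|t_l|)$ and pass to the limit. We get vectors $\hat v$ and $\hat v'+\hat tX$. If $t_l$ is bounded, then $(\hat v,\hat v')$ is a positive multiple of $(v,v')$. If $|t_l|\to\infty$, then $\hat v=\hat v'=0$ and $|\hat t|=1$.

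Use the linearized flow of $X$ to transport $\hat v$ forward to the limit point of entry into $U_\pm$, and $\hat v'+\hat tX$ backward to the limit point of departure from $U_\pm$. Both transports take a finite time. Denote the results by $\xi$ and $\xi'$. By (\ref{int}), $a=0$ at the first point and $b=0$ at the second. By (\ref{var}),
$$\xi_a=0,\qquad \xi'_b=0,\qquad \xi_z=\xi'_z .$$
Since $dx=a\,db+b\,da$, we have $dx(\xi)=dx(\xi')=0$. As $x$ is an integral of $X$, it follows that $dx(\hat v)=dx(\hat v')=0$. Thus $\hat v$ and $\hat v'$ are tangent to the factor $\T^m$.

The flow of $X$ commutes with the translations of this factor, so it leaves such vectors unchanged. Hence $\xi=\hat v$ and $\xi'=\hat v'+\hat tX$. Comparing the $z$-components, we obtain
$$\hat v=\hat v'\pm\hat tV .$$
This excludes the case $|t_l|\to\infty$. In the remaining case $dx(v)=0$ and $v'-v\in\R V$, so $(v,v')\in{\cal K}$. ~$\Box$

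\section{Proof of Theorem \ref{gen}}

\subsection{Hyperbolicity of the return map and absence of domination}

Let a linear map $D$ satisfy (\ref{L}), and let $v'=ADA\,v$. Applying (\ref{L}) to the pair $(Av,A^{-1}v')$ and using $\lambda^2\geq10L$, we get
\begin{equation}\label{tenth}
|v^u|+|v'^{s}|\leq\tfrac1{10}\,(|v^s|+|v'^{u}|).
\end{equation}
Introduce the cones ${\cal C}^u=\{|v^s|\leq\frac12|v^u|\}$ and ${\cal C}^s=\{|v^u|\leq\frac12|v^s|\}$. If $v\notin{\cal C}^s$, then $|v|\leq2|v^u|$, and (\ref{tenth}) gives $|v'^{u}|\geq8|v^u|+10|v'^{s}|$. So $v'\in{\cal C}^u$ and $|v'|\geq4|v|$. The symmetric statement holds for the inverse map. By Lemma \ref{passage} and the choice of $L$, this applies to both factors in (\ref{Psi}). Therefore, wherever $\Psi$ or $\Psi^{-1}$ is defined,
\begin{equation}\label{cones}
\begin{array}{lll}
v\notin{\cal C}^s&\Rightarrow& D\Psi\,v\in{\cal C}^u,\quad |D\Psi\,v|\geq4|v|,\\[2pt]
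v\notin{\cal C}^u&\Rightarrow& D\Psi^{-1}v\in{\cal C}^s,\quad |D\Psi^{-1}v|\geq4|v|.
\end{array}
\end{equation}
By the usual cone criterion, every bi-infinite orbit of $\Psi$ has an invariant splitting into two $k$-dimensional subspaces. One is expanded and the other is contracted by a factor at least $4$ at each step.

The tori $\Lambda_\pm$ contain no periodic orbits. By Lemma \ref{passage}(i), every periodic orbit crosses $T$, so its multipliers are as stated in (b). If the forward images of a vector under $D\Psi$ tend to zero, then the vector lies in ${\cal C}^s$, by (\ref{cones}). So the traces on $T$ of the stable manifolds of periodic orbits are tangent to ${\cal C}^s$. Likewise, the traces of unstable manifolds are tangent to ${\cal C}^u$. Every homoclinic or heteroclinic orbit between periodic orbits crosses $T$, so it is transverse. This proves (b).

An ergodic measure which is not supported on $\Lambda_+$ or $\Lambda_-$ gives a positive weight to a flow box around $T$, by recurrence and Lemma \ref{passage}(i). Its typical orbits cross $T$ with a positive frequency. Hence it has $k$ positive and $k$ negative Lyapunov exponents, i.e. it is hyperbolic.

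Suppose there is a dominated splitting $E\oplus F$ of $TN/\R Z$ or of $TN$. Then, for every ergodic measure, all exponents in $F$ are strictly larger than all exponents in $E$. On $\Lambda_+$ one exponent is positive, one is negative, and the rest are zero. So $\dim E=1$ or $\dim F=1$; these dimensions are constant because $N$ is connected. But for the continuation of the orbit $\Gamma$ the two largest exponents coincide, and so do the two smallest. This contradiction proves (a).

\subsection{Stable and unstable leaves}

Assume now that $Z$ preserves a volume. Then $\Psi$ preserves a finite measure equivalent to the Lebesgue measure on $T$. Almost every orbit crosses $T$ infinitely often in both directions and has non-zero exponents transverse to the flow.

We use Pesin theory \cite{Pe,BP} in the following form. Almost every point has $k$-dimensional immersed strong stable and strong unstable manifolds. Distances and tangent vectors in them are contracted exponentially in forward and backward time, respectively. Their saturations by the flow are the weak manifolds. These laminations are absolutely continuous, which has two standard consequences:

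\smallskip
\noindent(AC1) a set of full volume has full measure in the weak unstable manifold of almost every point;

\noindent(AC2) if a subset of a transversal to the stable lamination has zero measure in the transversal, then the stable manifold of almost every point misses it.
\smallskip

For a typical or a periodic point $p\in T$, let $W^s(p)$ be the component containing $p$ of the intersection of its weak stable manifold with $T$. The component is taken in the intrinsic topology. Define $W^u(p)$ in the same way. All points of $W^s(p)$ return to $T$ infinitely often, and $\Psi(W^s(p))\subset W^s(\Psi p)$. The forward images of tangent vectors to $W^s(p)$ tend to zero. By (\ref{cones}), these vectors lie in ${\cal C}^s$ and are contracted by a factor at least $4$ at each return.

\begin{lemma}\label{leaves}
For almost every $p\in T$, and for every periodic $p$, each lift of $W^s(p)$ to $\R^{2k}$ is the graph of a $\frac12$-Lipschitz map from the whole of $E^s$ to $E^u$. The symmetric statement holds for $W^u(p)$.
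\end{lemma}

{\em Proof}. We first show that $W^s(p)$ is complete in its intrinsic metric. Let $\gamma:[0,1)\to W^s(p)$ be a path of finite length starting at $p$. By Poincar\'e recurrence (or by periodicity), there are $\rho>0$ and arbitrarily large $j$ such that the closed intrinsic $\rho$-ball about $\Psi^jp$ in $W^s(\Psi^jp)$ is compact. The length of $\Psi^j\gamma$ tends to zero. So, for one of these $j$, the path $\Psi^j\gamma$ has an endpoint in $W^s(\Psi^jp)$.

It remains to pull this endpoint back, one step at a time. Suppose that $\gamma'$ and $\Psi\gamma'$ are paths of finite length in stable leaves, and that $\Psi\gamma'$ has an endpoint in its leaf. The increment $\Delta$ of Lemma \ref{passage} has the differential $DP-id$ in the entrance coordinates. Hence $\Delta$ is bounded along $\gamma'$. By Lemma \ref{passage}(ii), the return time is bounded along $\gamma'$ too. Therefore the limit point of $\gamma'$ in $T$ belongs to the domain of $\Psi$, and its image is the endpoint of $\Psi\gamma'$. Near these points $\Psi$ is a diffeomorphism defined by the flow, so $\gamma'$ has an endpoint in its own leaf. This proves completeness.

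A lift of $W^s(p)$ is connected, complete and tangent to ${\cal C}^s$. Its projection to $E^s$ is a local diffeomorphism which preserves the norm of tangent vectors. So this projection is a covering, hence a diffeomorphism. ~$\Box$

\medskip
Let $p$ and $q$ be two such points in the same torus $T_i$. Lift them to points at the distance ${\rm dist}(p,q)$ from each other. By Lemma \ref{leaves} and the contraction principle, the corresponding graphs intersect. More precisely,
\begin{equation}\label{prod}
\begin{array}{c}
\mbox{\em $W^s(p)$ meets $W^u(q)$ at a point which is joined to $p$ and to $q$,}\\
\mbox{\em within these leaves, by paths of length at most $2\,{\rm dist}(p,q)$.}
\end{array}
\end{equation}

By Katok's closing lemma (\cite{Ka}; see \cite{LY} for flows), the support of a hyperbolic ergodic measure of a non-singular $C^2$ flow lies in the closure of the set of periodic orbits. Applying it to the ergodic components of the volume, we see that periodic orbits are dense. By (\ref{prod}), two periodic orbits which meet the same $T_i$ are homoclinically related. A non-empty open subset of $T_1$ is mapped by $\Psi$ into $T_2$, so some periodic orbit meets both tori. Homoclinic relation is transitive, and (c) follows.

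\subsection{Ergodicity and the Bernoulli property}

Denote the flow of $Z$ by $\varphi^t$. We treat invariant functions and eigenfunctions together. Let $u$ be a measurable function such that $|u|\leq1$ and $u\circ\varphi^t=e^{i\beta t}u$ almost everywhere for each $t$, where $\beta\in\R$.

First we choose a good version of $u$. Take continuous functions $f_l\to u$ in $L^2$. By the ergodic theorem, the forward and backward time averages of $e^{-i\beta t}f_l\circ\varphi^t$ exist almost everywhere. Both equal the orthogonal projection of $f_l$ onto the eigenspace. Along a subsequence, they converge to $u$ almost everywhere. We redefine $u$ as this limit, on an invariant set $N_0$ of full volume where the averages exist, agree and converge. Then the eigenfunction equation holds everywhere on $N_0$, and $u$ takes equal values at any two points of $N_0$ in one strong stable or strong unstable manifold. By invariance, $N_0\cap T$ has full measure in $T$.

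\begin{lemma}\label{lip}
On each $T_i$, the function $u$ coincides almost everywhere with a Lipschitz function whose Lipschitz constant is at most $C|\beta|$.
\end{lemma}

{\em Proof}. Regard $\tau$ as a function on $T$, and put $\tau_j=\sum_{l<j}\tau\circ\Psi^l$. For a vector $v$ tangent to $W^s(p)$ we have $D\varphi^{\tau_j}v=D\Psi^jv-d\tau_j(v)Z$. Hence the unique number $\theta(v)$ for which $v+\theta(v)Z$ is a strong stable vector is
$$\theta(v)=\sum_{l\geq0}d\tau(D\Psi^lv).$$
By (\ref{dtau}) and (\ref{cones}), $|\theta(v)|\leq C|v|$. Integrating $\theta$ along a path of length $\ell$ in $W^s(p)$ from $p$ to a point $o$, we find that $\varphi^t(o)$ lies in the strong stable manifold of $p$ for some $|t|\leq C\ell$. So, if $p,o\in N_0$, then
$$|u(p)-u(o)|\leq C|\beta|\,\ell .$$
The same estimate holds along unstable leaves.

By (AC1), for almost every $q$ the set $W^u(q)\setminus N_0$ has zero measure in $W^u(q)$. For such $q$, by (AC2), the leaf $W^s(p)$ misses this set for almost every $p$. So, for almost every pair $(p,q)\in T_i\times T_i$, the point given by (\ref{prod}) lies in $N_0$. Hence $|u(p)-u(q)|\leq C|\beta|\,{\rm dist}(p,q)$ for almost every pair, which proves the lemma. ~$\Box$

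\medskip
If $\beta=0$, then $u$ is constant almost everywhere on each $T_i$. The two constants are equal, since an open subset of $T_1$ is mapped into $T_2$. Almost every orbit meets $T$, so the volume is ergodic.

Assume, finally, that $V_-$ is a negative multiple of $V_+$. Let $u$ be a non-zero eigenfunction. By ergodicity we may normalize it so that $|u|=1$. We take its continuous version on $T$. Then
\begin{equation}\label{eig}
u(\Psi p)=e^{i\beta\tau(p)}u(p)
\end{equation}
on the whole domain of $\Psi$. In the exit coordinates on $T_1$, a continuous argument of $u$ is the sum of a linear function $\alpha:\R^{2k}\to\R$ and a periodic function.

Consider the segment $\{|x|\leq\frac38,\ z=0\}$ in the first entrance torus. The orbit of $x=0$ exits $W$ on the first sheet, while the orbits of $x=\pm\frac38$ exit on the second. Let $(x_-,x_+)$ be the largest interval around $0$ whose orbits all exit $W$. The exit sheet is locally constant. So all these orbits exit on the first sheet, $-\frac38<x_-<0<x_+<\frac38$, and the orbits of $x_\pm$ never exit. Before an orbit enters $U$, its coordinate $x$ is almost conserved. Therefore, as $x\to x_\pm$, the orbit passes through $U_\pm$, and $\tau\to\infty$.

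By continuity, (\ref{eig}) implies that $\beta\tau-\alpha(\Delta)$ is bounded on $(x_-,x_+)$. Divide by $\tau$, let $x\to x_\pm$, and use (\ref{drift}). We obtain
$$\beta=\alpha(V_+)=\alpha(V_-).$$
As $V_-$ is a negative multiple of $V_+$, this forces $\beta=0$. So the flow is weakly mixing.

A weakly mixing $C^2$ flow which preserves a smooth measure and has non-zero exponents transverse to the flow is Bernoulli \cite{Pe,OW}. This finishes the proof of Theorem \ref{gen} and, by Lemma \ref{kam}, of Theorem \ref{main}. ~$\Box$

\end{document}
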